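\documentclass[10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\KO}{\mathcal O}
\newcommand{\SA}{\mathscr A}
\newcommand{\SD}{\mathscr D}
\newcommand{\SH}{\mathscr H}
\newcommand{\SL}{\mathscr L}
\newcommand{\SM}{\mathscr M}
\newcommand{\SX}{\mathscr X}
\newcommand{\SY}{\mathscr Y}
\newcommand{\Xan}{X^{\mathrm{an}}}
\newcommand{\Uan}{U^{\mathrm{an}}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\CPSH}{\mathrm{CPSH}}
\newcommand{\metr}{\|\hspace{1ex}\|}
\newcommand{\eps}{\varepsilon}
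\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}

\title[An elementary approach to the Monge--Amp\`ere equation]
{An elementary approach to the non-Archimedean Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on a smooth projective variety over a complete
discretely valued field. We give an elementary proof that continuous metrics of
$L$ have continuous semipositive envelopes, and we deduce that the
Monge--Amp\`ere equation is solvable for measures on the skeleton of an
SNC-model. In mixed characteristic, Fang, Gubler and K\"unnemann obtained these
results with test ideals, under resolution hypotheses. Our argument rests on
Taylor expansion and a count of lengths of lattices. It needs no resolution of
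singularities and works in every characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a complete discretely valued field $K$, a smooth projective variety $X$ of
dimension $n$ over $K$ and an ample line bundle $L$ on $X$. To every continuous
semipositive metric of $L$, Chambert-Loir \cite{Cha06} attaches a positive Radon
measure of mass $\deg_L(X)$ on the Berkovich space $\Xan$. Prescribing this
measure leads to the \emph{non-Archimedean Monge--Amp\`ere equation}
\begin{equation}\label{eq:MA}
c_1(L,\metr)^{\wedge n}=\mu .
\end{equation}
It is the counterpart of the problem in K\"ahler geometry that was posed by
Calabi and settled by Yau.

By a theorem of Yuan and Zhang \cite{YZ17}, any two solutions of \eqref{eq:MA}
are proportional. In residue characteristic zero, existence is due to Boucksom,
Favre and Jonsson \cite{BFJ15}, for measures $\mu$ on the skeleton of an
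SNC-model. An algebraicity hypothesis in their work was lifted in \cite{BGJKM}.
The characteristic matters above all in the proof that the semipositive envelope
of a continuous metric is continuous. This is derived in \cite{BFJ16} from
multiplier ideals on regular models, and so it depends on Hironaka's theorem and
on vanishing theorems.

Later work kept this plan and found substitutes for multiplier ideals. Gubler,
Jell, K\"unnemann and Martin \cite{GJKM} used test ideals to treat varieties of
geometric origin in characteristic $p$, subject to resolution of singularities.
Fang, Gubler and K\"unnemann \cite{FGK} treated mixed characteristic. They assume
resolution for the continuity of envelopes, and also embedded resolution for
\eqref{eq:MA}. Their proof needs subadditivity and global generation for the test
ideals of \cite{BMP}, a theory built on perfectoid methods and a $p$-adic
Riemann--Hilbert correspondence. Recently Wu \cite{Wu26} extended the continuity
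of envelopes to normal varieties in residue characteristic zero, and Fang, Han and
Xia \cite{FHX} proved it for unibranch varieties over algebraically closed
trivially valued fields. In both papers the smooth case again comes from
multiplier or test ideals.

The purpose of this paper is to show that neither these ideals nor resolution of
singularities are needed. The following two results hold whatever the
characteristics of $K$ and of its residue field.

\begin{theo}\label{intro:envelope}
The semipositive envelope of every continuous metric of $L$ is a continuous
semipositive metric.
\end{theo}

\begin{theo}\label{intro:MA}
Let $\mu$ be a positive Radon measure of mass $\deg_L(X)$ whose support lies in
the skeleton of a projective SNC-model of $X$. Then \eqref{eq:MA} has a continuous
semipositive solution, and this solution is unique up to scaling.
\end{theo}

They are proved as Theorems \ref{thm:envelope} and \ref{thm:MA}. In mixed
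characteristic they give \cite[Theorems 1.1 and 1.2]{FGK} with the resolution
hypotheses removed. Section \ref{sec:real} adds the version for real classes,
which corresponds to \cite[Theorem 8.1]{FGK}.

The proof of Theorem \ref{intro:envelope} has two steps. First, a bounded monotone
sequence of semipositive metrics converges uniformly on any set of points at which
many sections are not too small. Indeed, each jump at such a point uses up a
definite amount of a finite volume. Second, differentiation raises pole orders on
a model by a bounded amount. Hence a local weight of the envelope has the same
value at a point $x$ as at the Gauss point $x_r$ of a small polydisc around $x$.
The first step applies to the set of all these points $x_r$.

The first step also shortens the variational method of \cite{BFJ15}, because it
produces a continuous maximizer directly. We therefore need no singular psh
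functions, no capacities and no Ko{\l}odziej estimate. As in \cite{FGK}, the proof
of Theorem \ref{intro:MA} quotes uniqueness from \cite{YZ17} and the
differentiability of volumes from \cite{BGJKM}. Neither is used for
Theorem~\ref{intro:envelope}.

Both steps have antecedents. Multiplying by powers of one section to make a volume
grow is a familiar device, compare \cite{FKL16}. Over trivially valued fields,
Boucksom and Jonsson \cite{BJ22} control psh functions at valuations of linear
growth by energy estimates, and Proposition \ref{prop:monotone} is an elementary
statement of the same kind. Differentiation of sections at the cost of a twist
proportional to the order is used by Ein, Lazarsfeld and Nakamaye \cite{ELN96}.
The map $x\mapsto x_r$ is a version in \'etale coordinates of Berkovich's
homotopies \cite[Chapter 6]{Ber90}, and it imitates the regularization of complex
psh functions by suprema over balls.

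\section{Model metrics, small sections and psh envelopes}\label{sec:prelim}

In this section we fix notation and describe envelopes by sections. The material
is standard, and our terminology is that of \cite[\S 2]{BGJKM}. Let $K^\circ$ be
the valuation ring of $K$ and $\pi$ a uniformizer, with $\log|\pi|=-1$. Varieties
are integral. We assume $n\geq 1$, as otherwise $\Xan$ is a point.

A \emph{model} of $X$ is a proper flat $K^\circ$-scheme with generic fibre $X$. An
extension of $L$ to a $\Q$-line bundle on a model defines a \emph{model metric}.
A \emph{closed $(1,1)$-form} is a real numerical class on a model, taken up to
pull-back to higher models, and it is \emph{semipositive} if it is nef on the
special fibre. The \emph{curvature form} of a model metric is the class of the
$\Q$-line bundle defining it. Logarithms of quotients of model metrics are called
\emph{model functions}. They form a dense $\Q$-subspace $\SD(X)$ of $C^0(\Xan)$
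\cite[Theorem 7.12]{Gub98}. We will use the following fact
\cite[Proposition 4.11]{GM19}, which comes from the cofinality of blow-ups in the
special fibre.
\begin{equation}\label{eq:amplemodel}
\begin{minipage}{0.85\textwidth}
Every model of $X$ is dominated by a model on which $L$ extends to an ample
$\Q$-line bundle.
\end{minipage}
\end{equation}

Choose a normal model $\SX$ and a line bundle $\SL$ on $\SX$ extending $L$. Let
$\metr$ be the resulting metric on $L$ and its powers, and let $\theta$ be its
curvature form. A model function $\varphi$ is \emph{$\theta$-psh} if the curvature
form $\theta+dd^c\varphi$ of $\metr e^{-\varphi}$ is semipositive. We write
$\CPSH(\theta)$ for the set of uniform limits of such functions. The
\emph{envelope} of $u\in C^0(\Xan)$ is the pointwise supremum
\[
P_\theta(u)\coloneqq\sup\{\varphi\in\SD(X)\mid
\varphi\text{ is $\theta$-psh and }\varphi\leq u\}.
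\]
It dominates every $\varphi\in\CPSH(\theta)$ with $\varphi\leq u$. For
$k\in\N_{>0}$ and $v\in\SD(X)$, the definition gives
\begin{gather}
P_{k\theta}(ku)=kP_\theta(u),\qquad
P_\theta(u)=P_{\theta+dd^cv}(u-v)+v,\label{eq:formal}\\
\sup|P_\theta(u)-P_\theta(u')|\leq\sup|u-u'|.\label{eq:lipschitz}
\end{gather}

For a bounded function $u\colon\Xan\to\R$, the \emph{small sections} form a
$K^\circ$-lattice
\[
\Lambda_m(u)\coloneqq\{s\in H^0(X,L^m)\mid \log\|s\|\leq mu\text{ on }\Xan\}.
\]
We have $\Lambda_m(u+1)=\pi^{-m}\Lambda_m(u)$. Since $\SX$ is normal,
$\Lambda_m(0)=H^0(\SX,\SL^m)$ \cite[Lemma 2.2.4]{BGJKM}.

\begin{defi}
A bounded function on $\Xan$ is \emph{sectional} if it is the pointwise supremum
of a family of functions $\frac1m\log\|s\|$ with $m\geq1$ and $s\in H^0(X,L^m)$.
A \emph{Fubini--Study function} is a function $\frac1m\log\max_i\|s_i\|$, where
the $s_i$ are finitely many sections of $L^m$ without common zero.
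\end{defi}

Fubini--Study functions are $\theta$-psh model functions, as they arise by pulling
back $\KO(1)$ from a projective space over $K^\circ$. They are stable under finite
maxima and under addition of rational constants. In particular $P_\theta(u)$ is
bounded. Put
\[
\varphi_m\coloneqq\frac1m\log\max_{s\in\Lambda_m(0)}\|s\|.
\]
This is the function $\frac1m\log|\mathfrak a_m|$ attached to the base ideal
$\mathfrak a_m$ of $\SL^m$. The maximum may be taken over a basis of
$\Lambda_m(0)$, so $\varphi_m$ is a Fubini--Study function for large $m$. The
sequence $(m\varphi_m)$ is superadditive.

\begin{lemma}\label{lem:FS}
Let $u\in C^0(\Xan)$.
\begin{enumerate}
\item[(i)] Every element of $\CPSH(\theta)$ is a uniform limit of Fubini--Study
functions, and hence is sectional.
\item[(ii)] If $P_\theta(u)$ is continuous, then $P_\theta(u)\in\CPSH(\theta)$.
\item[(iii)] We have $\Lambda_m(P_\theta(u))=\Lambda_m(u)$ for all $m\geq1$.
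\item[(iv)] The sequence $(\varphi_{j!})_j$ increases pointwise to
$P_\theta(0)=\sup_m\varphi_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be a $\theta$-psh model function. Then $\metr e^{-\varphi}$ is given
by a nef $\Q$-line bundle $\SM$ on some model. By \eqref{eq:amplemodel} we may
assume that this model carries an ample $\Q$-line bundle $\SA$ extending $L$. For
rational $0<t<1$, the bundle $(1-t)\SM+t\SA$ is ample, so it has a globally
generated multiple. Its metric is thus given by a Fubini--Study function, which
tends uniformly to $\varphi$ as $t\to0$. By subtracting small constants we can
approximate from below. This proves (i).

It follows that $P_\theta(u)$ is the supremum of the directed family of
Fubini--Study functions $\psi\leq u$. Dini's theorem gives (ii). If
$s\in\Lambda_m(u)$ and $\psi$ is in this family, then so is
$\max(\psi,\frac1m\log\|s\|)$, which gives (iii). For $u=0$ each $\psi$ lies below
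some $\varphi_m$, and $\varphi_m\leq\varphi_{km}\leq P_\theta(0)$. This gives (iv).
\end{proof}

\section{Monotone convergence on thick sets}

In this section we carry out the first step of the proof. We write
$\|t\|_{\sup}$ for the maximum of $\|t\|$ on $\Xan$.

\begin{defi}\label{def:thick}
A subset $\Sigma$ of $\Xan$ is \emph{thick} if there is a constant $C>0$ and, for
every large $b\in\N$, a subspace $V_b\subset H^0(X,L^b)$ of dimension at least
$b^n/C$ such that
\[
\|t\|_{\sup}\leq e^{Cb}\,\|t(y)\|\qquad(t\in V_b,\ y\in\Sigma).
\]
\end{defi}

\begin{prop}\label{prop:monotone}
A uniformly bounded monotone sequence of sectional functions converges uniformly
on every thick set $\Sigma$.
\end{prop}

\begin{proof}
After adding an integer, we may assume that the functions take values in $[0,M]$
with $M\in\N$. Suppose that the convergence is not uniform. Then there are
$\eps>0$ and a subsequence in which any two consecutive terms differ by more than
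$\eps$ at some point of $\Sigma$. Choose $N\in\N$ with $N\eps\geq M+C+1$, and
write $m=(N+1)b$.

Let $\psi\leq\psi'$ be two consecutive terms. We claim that
\begin{equation}\label{eq:jump}
\length\bigl(\Lambda_m(\psi')/\Lambda_m(\psi)\bigr)\geq b^{n+1}/C
\end{equation}
for all sufficiently divisible $b$. Pick $y\in\Sigma$ with
$\psi'(y)>\psi(y)+\eps$. As $\psi'$ is sectional, there are $k\geq 1$ and
$s\in\Lambda_k(\psi')$ with $\log\|s(y)\|\geq k(\psi(y)+\eps)$. Let $b$ be a large
multiple of $k$ and put $V_b^\circ\coloneqq V_b\cap\Lambda_b(0)$. Since
$\psi'\geq0$, we have a map
\[
V_b^\circ\longrightarrow\Lambda_m(\psi')/\Lambda_m(\psi),\qquad
t\longmapsto s^{Nb/k}\,t .
\]
If $t$ lies in its kernel, then evaluation at $y$ gives
\[
\log\|t(y)\|\leq m\psi(y)-Nb(\psi(y)+\eps)=b(\psi(y)-N\eps)\leq-(C+1)b .
\]
By thickness $\|t\|_{\sup}\leq e^{-b}$, that is, $t\in\pi^bV_b^\circ$. So the
image has length at least $b\dim V_b$, which proves \eqref{eq:jump}.

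Now add up \eqref{eq:jump} over $q$ successive steps of the subsequence. For
sufficiently divisible $b$ we get
\[
q\,b^{n+1}/C\leq\length\bigl(\Lambda_m(M)/\Lambda_m(0)\bigr)
=Mm\dim H^0(X,L^m)\leq C'b^{n+1},
\]
with $C'$ independent of $q$ and $b$. This is absurd for $q>CC'$.
\end{proof}

\section{Taylor coefficients and pole orders}

In this section we use the smoothness of $X$. The model $\SX$ may be singular.

Let $\sigma$ be a non-zero element of $\pi\Lambda_1(0)$. Its non-vanishing locus
is an affine open subset $U=\Spec A$ of $X$. The ring $A$ is the increasing union
of the $K^\circ$-modules
\[
A_m\coloneqq\sigma^{-m}\Lambda_m(0)\qquad(m\geq1),
\]
and we have $1\in A_1$ and $A_mA_{m'}\subset A_{m+m'}$. A \emph{chart} consists of
such a section $\sigma$ and of functions $z_1,\dots,z_n\in A_1$ which define an
\'etale morphism $U\to\mathbb A^n_K$.

Any given point of $X$ lies in a chart once $\SL$ is replaced by a suitable power.
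Indeed, \'etale coordinates exist on a neighbourhood of the point. As $L$ is
ample, this neighbourhood can be shrunk to the non-vanishing locus of a section of
a power of $L$. We multiply that section by a large power of $\pi$, and then raise
it to a large power to achieve $z_i\in A_1$.

Fix a chart. By \'etaleness there is a unique homomorphism of $K$-algebras
\[
\tau\colon A\longrightarrow A[[T_1,\dots,T_n]],\qquad
\tau(f)=\sum_{\alpha\in\N^n}(D^\alpha f)\,T^\alpha,
\]
with $D^0f=f$ and $\tau(z_i)=z_i+T_i$. The same holds, compatibly, on every affine
open subset of $U$. If $K$ has characteristic zero, then
$D^\alpha=\partial^\alpha/\alpha!$ with $\partial_i=\partial/\partial z_i$.

\begin{lemma}\label{lem:poles}
There is $c\in\N$ such that $D^\alpha A_m\subset A_{m+c|\alpha|}$ for all $m$ and
$\alpha$.
\end{lemma}

\begin{proof}
Cover $\SX$ by finitely many non-empty affine open sets $\Spec B$ on which $\SL$
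is trivial, and let $h\in\pi B$ correspond to $\sigma$. Then $\Spec B[1/h]$ is
open in $U$, and $A_m$ is the intersection of the modules $h^{-m}B$. So it is
enough to find for each $B$ a number $c$ with
\begin{equation}\label{eq:localpoles}
D^\alpha(h^{-m}B)\subset h^{-m-c|\alpha|}B\qquad\text{for all $m$ and $\alpha$}.
\end{equation}

Assume that $K$ has characteristic zero. Since $B$ is a finitely generated
$K^\circ$-algebra, there is $a\in\N$ with $\partial_iB\subset h^{-a}B$ for all
$i$. For $g\in B$ we get
\[
\partial_i(h^{-m}g)=h^{-m}\partial_ig-mh^{-m-1}g\,\partial_ih\in h^{-m-a-1}B .
\]
Let $\nu$ be the valuation of $p$ if the residue characteristic is $p>0$, and let
$\nu=0$ otherwise. The valuation of $\alpha!$ is at most $\nu|\alpha|$, so
$1/\alpha!\in h^{-\nu|\alpha|}B$. Hence \eqref{eq:localpoles} holds with
$c=a+1+\nu$. Fields $K$ of positive characteristic are treated in the next remark.
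\end{proof}

\begin{rem}\label{rem:charp}
The following proof of \eqref{eq:localpoles} works for every $K$ and is not needed
in mixed characteristic. It is the usual argument for Eisenstein's theorem on
algebraic power series. Let $y_1,\dots,y_N$ generate $B$ over $K^\circ$, put
$y_0=1/h$ and let $I$ be the ideal of the diagonal in $B[1/h]\otimes_KB[1/h]$.
Over the first factor, $I/I^2$ is spanned by the $dz_i$, and $I^2$ is spanned by
the monomials of degree at least two in the elements $1\otimes y_j-y_j\otimes1$.
Applying $f\otimes g\mapsto f\tau(g)$, we see that the series
$\delta_j\coloneqq\tau(y_j)-y_j$ satisfy equations
\[
\delta_j=\ell_j(T)+Q_j(\delta_0,\dots,\delta_N).
\]
Here $\ell_j$ is a linear form and $Q_j$ is a polynomial without terms of degree
less than two. Choose $a\geq1$ such that all their coefficients lie in $h^{-a}B$.
After the substitutions $T=h^{2a}T'$ and $\delta_j=h^a\delta_j'$, the
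$\delta_j'$ satisfy equations of the same shape with coefficients in $B$. They
have no constant term, so induction on the degree gives $\delta'_j\in B[[T']]$.
Therefore $\tau(B)\subset B[[T']]$, and $\tau(h)/h$ is an element of $B[[T']]$
with constant term $1$. We conclude that $\tau(h^{-m}B)\subset h^{-m}B[[T']]$,
which is \eqref{eq:localpoles} with $c=2a$.
\end{rem}

\section{The envelope of the zero function}

We now combine the two preceding sections. Recall that $\SL$ is any extension of
$L$ to any normal model $\SX$, and that $\theta$ is its curvature form.

\begin{theo}\label{thm:zero}
The function $P_\theta(0)$ is continuous, and the functions $\varphi_m$ converge
to it uniformly on $\Xan$.
\end{theo}

\begin{proof}
Continuity is a local question, and by \eqref{eq:formal} it is not affected if we
replace $\SL$ by a power. So it suffices to prove continuity on a compact subset
$W$ of $\Uan$, where $U$ comes from a chart $(\sigma,z_1,\dots,z_n)$. On $\Uan$ we
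consider
\[
G_m\coloneqq\varphi_m-\log\|\sigma\|=\frac1m\log\max_{f\in A_m}|f|,\qquad
G\coloneqq P_\theta(0)-\log\|\sigma\|=\sup_mG_m .
\]
These functions are non-negative, and $|f|\leq e^{mG}$ for $f\in A_m$. Choose
$\gamma\geq 0$ with $G\leq\gamma$ on $W$. Put $r\coloneqq\frac12e^{-c\gamma}$,
with $c$ as in Lemma \ref{lem:poles}.

\emph{Step 1: The points $x_r$.}
For $x\in W$ and $f\in A_m$, Lemma \ref{lem:poles} yields
\begin{equation}\label{eq:cauchy}
|D^\alpha f(x)|\,r^{|\alpha|}\leq e^{(m+c|\alpha|)G(x)}\,r^{|\alpha|}
\leq2^{-|\alpha|}e^{mG(x)} .
\end{equation}
Thus $\tau$ induces a homomorphism from $A$ to the ring of power series converging
on the closed polydisc of radius $r$ over the completed residue field $\SH(x)$.
The Gauss norm of this ring is multiplicative, so the formula
\[
|f(x_r)|\coloneqq\max_\alpha|D^\alpha f(x)|\,r^{|\alpha|}\qquad(f\in A)
\]
defines a point $x_r\in\Uan$. By \eqref{eq:cauchy} the terms of this maximum tend
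to zero uniformly on $W$, so the map $x\mapsto x_r$ is continuous. Moreover
$|f(x)|\leq|f(x_r)|\leq e^{mG(x)}$ for $f\in A_m$, and hence
\begin{equation}\label{eq:invariance}
G(x_r)=G(x)\qquad(x\in W).
\end{equation}

\emph{Step 2: The set $\Sigma\coloneqq\{x_r\mid x\in W\}$ is thick.}
Let $V_b$ consist of the sections $t=f\sigma^b$ where $f=Q(z_1,\dots,z_n)$ for a
polynomial $Q$ over $K$ of degree at most $b$. The $z_i$ are algebraically
independent, so $\dim V_b=\binom{b+n}{n}$. Write $|Q|$ for the largest absolute
value of a coefficient of $Q$. All monomials of degree at most $b$ in the $z_i$
lie in $A_b$, so $\|t\|_{\sup}\leq|Q|$. For $x\in W$, Taylor's formula reads
\[
Q(T)=\sum_{|\alpha|\leq b}D^\alpha f(x)\,(T-z(x))^\alpha
\quad\text{in }\SH(x)[T].
\]
As $|z_i(x)|\leq e^\gamma$, it follows that
\[
\|t\|_{\sup}\leq|Q|\leq(e^\gamma/r)^b\,|f(x_r)|
=(e^\gamma/r)^b\,\|\sigma(x_r)\|^{-b}\,\|t(x_r)\| .
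\]
By \eqref{eq:invariance} we have
$-\log\|\sigma(x_r)\|\leq\gamma-\inf P_\theta(0)$. Hence $\Sigma$ is thick.

\emph{Step 3: Conclusion.}
By Lemma \ref{lem:FS}(iv) and Proposition \ref{prop:monotone}, the differences
$G-G_{j!}=P_\theta(0)-\varphi_{j!}$ tend to zero uniformly on $\Sigma$. In view of
\eqref{eq:invariance}, the continuous functions $x\mapsto G_{j!}(x_r)$ converge to
$G$ uniformly on $W$. So $G$, and with it $P_\theta(0)$, is continuous on $W$.

It remains to prove the second claim. Given $\eps>0$, Dini's theorem provides an
arbitrarily large $k$ with $\varphi_k\geq P_\theta(0)-\eps$ on $\Xan$. Write
$m=qk+l$ with $k\leq l<2k$. Superadditivity gives
$m\varphi_m\geq qk\varphi_k+l\varphi_l\geq m\varphi_k-O(1)$. Hence
$P_\theta(0)-2\eps\leq\varphi_m\leq P_\theta(0)$ for large $m$.
\end{proof}

\section{The envelope of a continuous function}

The passage to general $u$ is the formal reduction of \cite[\S 8]{BFJ16}. It needs
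no resolution here, because Theorem \ref{thm:zero} holds on every normal model.

\begin{theo}\label{thm:envelope}
For every $u\in C^0(\Xan)$ we have $P_\theta(u)\in\CPSH(\theta)$.
\end{theo}

\begin{proof}
By Lemma \ref{lem:FS}(ii) we have to show that $P_\theta(u)$ is continuous. By
\eqref{eq:lipschitz} we may assume that $u$ is a model function. For some
$k\geq1$, the form $\theta'\coloneqq k(\theta+dd^cu)$ then comes from a line bundle
extending $L^k$ on some model, which we may replace by its normalization. Now
\eqref{eq:formal} gives $P_\theta(u)=u+\frac1kP_{\theta'}(0)$, and this function
is continuous by Theorem~\ref{thm:zero}.
\end{proof}

\section{Psh functions on a skeleton}\label{sec:skeleton}

In this section $\SX$ is a projective SNC-model. This means that $\SX$ is regular
and that its reduced special fibre is a divisor with strict normal crossings. We
recall the skeleton from \cite[\S\S 2.4 and 3.1]{MN15}, where the characteristic
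is arbitrary.

Let $\xi$ be a generic point of an intersection of $k$ components of the special
fibre, with multiplicities $N_1,\dots,N_k$ and local equations $h_1,\dots,h_k$.
A non-zero $f\in\KO_{\SX,\xi}$ has an expansion $\sum_\beta c_\beta h^\beta$ in
the completed local ring in which every $c_\beta$ is zero or a unit. The simplex
$\Delta_\xi=\{w\in\R_{\geq0}^k\mid\sum N_iw_i=1\}$ is embedded in $\Xan$ by
\begin{equation}\label{eq:monomial}
-\log|f(w)|=\min\{\langle w,\beta\rangle\mid c_\beta\neq0\}.
\end{equation}
The \emph{skeleton} $\Delta$ is the union of these finitely many simplices. Let
$\red$ be the reduction map of $\SX$. There is a continuous retraction
$\rho\colon\Xan\to\Delta$ such that $\red(x)$ lies in the closure of
$\red(\rho(x))$ and
\begin{equation}\label{eq:retraction}
|f(x)|\leq|f(\rho(x))|\qquad(f\in\KO_{\SX,\red(x)}).
\end{equation}

The next lemma is an estimate of Izumi type. The intersection argument in its
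proof is taken from \cite[\S 6]{BFJ16}.

\begin{lemma}\label{lem:skeleton}
The skeleton $\Delta$ is thick. There is a constant $C$ such that every
$\varphi\in\CPSH(\theta)$ is convex on each $\Delta_\xi$ and satisfies
\[
\varphi\leq\varphi\circ\rho,\qquad \sup_{\Xan}\varphi\leq\inf_\Delta\varphi+C .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:FS}(i) it is enough to consider Fubini--Study functions.
Convexity and the first inequality follow from \eqref{eq:monomial} and
\eqref{eq:retraction}. The other two claims follow once we find $C$ with
\begin{equation}\label{eq:izumi}
\|s\|_{\sup}\leq e^{Cm}\|s(y)\|\qquad(m\geq1,\ s\in H^0(X,L^m),\ y\in\Delta).
\end{equation}
We may scale $s\neq0$ so that $s\in\Lambda_m(0)\setminus\pi\Lambda_m(0)$. On
$\Delta_\xi$ we have $w_i\leq1$, so $-\log\|s\|$ is at most the vanishing order
$\ord_\xi(s)$ by \eqref{eq:monomial}. We have to show $\ord_\xi(s)\leq Cm$.

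The closure of $\xi$ is regular. Blowing it up gives a regular projective model
$\SX'$, on which we fix an ample line bundle $\SA$. Let $Y_i$ be the components of
its special fibre and let $a_i\geq0$ be the order of $s$ along $Y_i$. One of the
$a_i$ equals $\ord_\xi(s)$. The horizontal part of the divisor of $s$ is
effective, so for each $j$ we have
\[
\sum_ia_i\,(Y_i\cdot\SA^{n-1}\cdot Y_j)\leq m\,(\SL\cdot\SA^{n-1}\cdot Y_j).
\]
For $i\neq j$ the coefficient of $a_i$ is non-negative, and it is positive if
$Y_i$ meets $Y_j$. In that case $a_i\leq C_1(m+a_j)$, with $C_1$ independent of
$s$ and $m$. Since $s\notin\pi\Lambda_m(0)$, some $a_j$ is smaller than the
multiplicity of $Y_j$ in the special fibre. This fibre is connected by Zariski's
theorem, as $\SX'$ is integral and $K^\circ$ is complete. Passing from component
to component, we obtain $a_i\leq Cm$ for all $i$.
\end{proof}

\section{Solution of the Monge--Amp\`ere equation}

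We first recall the formal properties of Monge--Amp\`ere measures. They come from
intersection theory on models and hold in every characteristic, see \cite{Cha06},
\cite[\S 2.4]{BGJKM} and \cite[\S 2]{YZ17}. Write
$\theta_\varphi\coloneqq\theta+dd^c\varphi$.

Given closed $(1,1)$-forms $\theta_i$ and functions $\psi_i\in\CPSH(\theta_i)$, the
product of the $n$ factors $\theta_i+dd^c\psi_i$ is a positive Radon measure on
$\Xan$. Its mass is the intersection number of the classes $\{\theta_i\}$ induced
on $X$. The product is symmetric and multilinear, and it is weakly continuous
under uniform convergence of the $\psi_i$. If $\Theta$ is a product of $n-1$ such
factors, then the pairing
\begin{equation}\label{eq:hodge}
(f,g)\longmapsto-\int f\,dd^cg\wedge\Theta
\end{equation}
on differences of such functions is symmetric and positive semidefinite. This is
the local Hodge index theorem. We put $\MA_\theta(\varphi)\coloneqq\theta_\varphi^n$.

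By the symmetry of \eqref{eq:hodge} there is an \emph{energy}
$E\colon\CPSH(\theta)\to\R$ with
\[
E(\varphi)-E(\psi)=\frac1{n+1}\sum_{j=0}^n
\int(\varphi-\psi)\,\theta_\varphi^{j}\wedge\theta_\psi^{n-j},
\]
see \cite[\S 6]{BFJ15}. It is non-decreasing, and
$E(\varphi+a)=E(\varphi)+a\{\theta\}^n$ for $a\in\R$. By the positivity of
\eqref{eq:hodge} the summands decrease with $j$, so that
\begin{equation}\label{eq:concave}
\int(\varphi-\psi)\,\MA_\theta(\varphi)\leq E(\varphi)-E(\psi).
\end{equation}

Finally we quote \cite[Theorem B]{BGJKM}, which is valid for normal projective
varieties over any complete discretely valued field. For $\varphi\in\CPSH(\theta)$
and a continuous function $f\geq0$, it says that
\begin{equation}\label{eq:volume}
\limsup_{m\to\infty}\frac{n!}{m^{n+1}}
\length\bigl(\Lambda_m(\varphi+tf)/\Lambda_m(\varphi)\bigr)
=t\int f\,\MA_\theta(\varphi)+o(t)
\end{equation}
as $t\downarrow0$. As in \cite[\S 6]{BGJKM}, this implies the orthogonality
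property.

\begin{lemma}\label{lem:orth}
For $u\in C^0(\Xan)$ we have $\int(u-P_\theta(u))\,\MA_\theta(P_\theta(u))=0$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:envelope} we may apply \eqref{eq:volume} to
$\varphi=P_\theta(u)$ and $f=u-\varphi$. By Lemma \ref{lem:FS}(iii) the left-hand
side vanishes for $0\leq t\leq1$.
\end{proof}

\begin{theo}\label{thm:MA}
Let $\Delta$ be the skeleton of a projective SNC-model of $X$ and let $\mu$ be a
positive Radon measure of mass $\{\theta\}^n$ with support in $\Delta$. Then
$\MA_\theta(\varphi)=\mu$ for some $\varphi\in\CPSH(\theta)$, and any two solutions
differ by a constant.
\end{theo}

\begin{proof}
The last claim is the theorem of Yuan and Zhang \cite[Corollary 1.2]{YZ17}. The
statement does not depend on the reference model $(\SX,\SL)$, and $L$ extends to
any regular model. So we may assume that we are in the situation of Section
\ref{sec:skeleton}. Following \cite{BFJ15}, we maximize on $\CPSH(\theta)$ the
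functional
\[
F(\psi)\coloneqq E(\psi)-\int\psi\,d\mu ,
\]
which is invariant under addition of constants.

\emph{Step 1: The supremum of $F$ is attained.}
Choose $\psi_j\in\CPSH(\theta)$ with $\sup\psi_j=0$ and $F(\psi_j)\to\sup F$. By
Lemma \ref{lem:skeleton}, the $\psi_j$ are convex on each simplex of $\Delta$ and
take values in $[-C,0]$ there. A uniformly bounded sequence of convex functions on
a relatively open convex set has a pointwise convergent subsequence
\cite[Theorem 10.9]{Roc70}. As $\Delta$ is a finite union of open faces, we may
assume that $(\psi_j)$ converges pointwise on $\Delta$ to a function $f$.

Fix a Fubini--Study function $\chi\leq-C$ and put
\[
g_{k,l}\coloneqq\max(\chi,\psi_k,\dots,\psi_l),\qquad
g_k\coloneqq\sup_{l\geq k}g_{k,l}.
\]
These functions are sectional and uniformly bounded on $\Xan$. We apply
Proposition \ref{prop:monotone} twice on the thick set $\Delta$. For the
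increasing sequence $(g_{k,l})_l$, it shows that $g_k$ is continuous on $\Delta$.
For the decreasing sequence $(g_k)$, it shows that $g_k\to f$ uniformly on
$\Delta$. Hence $f$ is continuous, and $\psi_j\leq f+\eps_j$ on $\Delta$ for
numbers $\eps_j\to0$.

Let $\varphi\coloneqq P_\theta(f\circ\rho)$, which lies in $\CPSH(\theta)$ by
Theorem \ref{thm:envelope}. From
$\psi_j\leq\psi_j\circ\rho\leq f\circ\rho+\eps_j$ we get
$\psi_j-\eps_j\leq\varphi$ on $\Xan$. Since $\varphi\leq f$ on $\Delta$, it follows
that
\[
F(\varphi)\geq E(\psi_j-\eps_j)-\int f\,d\mu
=F(\psi_j)-\eps_j\{\theta\}^n+\int(\psi_j-f)\,d\mu .
\]
The last integral tends to zero by dominated convergence. So $\varphi$
maximizes~$F$.

\emph{Step 2: The maximizer is a solution.}
Let $v\in C^0(\Xan)$. For $t>0$ put $\varphi^t\coloneqq P_\theta(\varphi+tv)$,
which lies in $\CPSH(\theta)$. Using in turn Lemma \ref{lem:orth}, inequality
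\eqref{eq:concave}, the maximality of $\varphi$ and the bound
$\varphi^t\leq\varphi+tv$, we find
\begin{align*}
t\int v\,\MA_\theta(\varphi^t)&=\int(\varphi^t-\varphi)\,\MA_\theta(\varphi^t)
\leq E(\varphi^t)-E(\varphi)\\
&\leq\int(\varphi^t-\varphi)\,d\mu\leq t\int v\,d\mu .
\end{align*}
By \eqref{eq:lipschitz}, $\varphi^t$ tends uniformly to $P_\theta(\varphi)=\varphi$
as $t\to0$. Dividing by $t$ and passing to the limit gives
$\int v\,\MA_\theta(\varphi)\leq\int v\,d\mu$. The same holds for $-v$, so
$\MA_\theta(\varphi)=\mu$.
\end{proof}

\begin{rem}
The continuous metrics of $L$ are the metrics $\metr e^{-u}$ with
$u\in C^0(\Xan)$. The semipositive envelope of such a metric is
$\metr e^{-P_\theta(u)}$. The metric is semipositive exactly when
$u\in\CPSH(\theta)$, and then its Chambert-Loir measure is $\MA_\theta(u)$. Thus
Theorems \ref{thm:envelope} and \ref{thm:MA} are Theorems \ref{intro:envelope} and
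\ref{intro:MA} of the introduction.
\end{rem}

\section{Real classes}\label{sec:real}

This section is a complement in which $\theta$ need not come from a line bundle.
The approximation by rational classes is modelled on
\cite[Appendix A]{BFJ15}, and the integration by parts in Step 3 goes back to
B{\l}ocki \cite{Blo03}. We write $\theta\leq\theta'$ if $\theta'-\theta$ is
semipositive.

\begin{theo}
Theorem \ref{thm:envelope}, Lemma \ref{lem:orth} and Theorem \ref{thm:MA} hold for
every closed $(1,1)$-form $\theta$ whose class $\{\theta\}$ on $X$ is ample.
\end{theo}

\begin{proof}
The claims are unchanged if we add $dd^cv$ to $\theta$ for some $v\in\SD(X)$. As
ampleness is an open condition, we can write $\theta=\sum a_i\eta_i$ with $a_i>0$
and with curvature forms $\eta_i$ of model metrics on ample line bundles. Repeated
use of \eqref{eq:amplemodel} gives $v_i\in\SD(X)$ and a projective model $\SY$, on
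which all these data are defined, such that the $\eta_i+dd^cv_i$ are nef and the
last one is ample. Then $\theta+\sum a_i'dd^cv_i$ is ample on $\SY$ for rational
$a_i'$ close to $a_i$. So we may assume that $\theta$ is an ample class on $\SY$.

\emph{Step 1: Envelopes and orthogonality.}
We may assume $u\geq0$. For rational $\eps>0$, choose a rational class
$\theta^\eps$ on $\SY$ with $\theta\leq\theta^\eps\leq(1+\eps)\theta$. A multiple
of $\theta^\eps$ comes from an ample line bundle, so the claims are known for
$\theta^\eps$. Put $\psi_\eps\coloneqq P_{\theta^\eps}(u)$. Then
$0\leq\psi_\eps\leq u$ and $\psi_\eps/(1+\eps)\in\CPSH(\theta)$, whence
\[
\psi_\eps/(1+\eps)\leq P_\theta(u)\leq\psi_\eps .
\]
Both bounds converge uniformly to $P_\theta(u)$, which therefore lies in
$\CPSH(\theta)$. By multilinearity, the measure
\[
(1+\eps)^n\,\MA_\theta\bigl(\psi_\eps/(1+\eps)\bigr)-\MA_{\theta^\eps}(\psi_\eps)
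\]
is positive of mass $O(\eps)$. So $\MA_{\theta^\eps}(\psi_\eps)$ converges weakly
to $\MA_\theta(P_\theta(u))$, and Lemma~\ref{lem:orth} passes to the limit.

\emph{Step 2: Existence.}
Choose an ample line bundle on $\SY$ whose class $\omega$ satisfies
$\theta\leq\omega\leq k\theta$ for some $k\in\N$. Its generic fibre extends to the
given SNC-model, with curvature form $\omega+dd^cv$ for some $v\in\SD(X)$. Since
$\CPSH(\theta+dd^cv)$ is contained in $\CPSH(\omega+dd^cv)$, its elements are
sectional for this extension and satisfy Lemma \ref{lem:skeleton}. In view of
Step 1, the existence proof of Theorem \ref{thm:MA} applies without change to
$\theta+dd^cv$.

\emph{Step 3: Uniqueness.}
Let $\varphi,\psi$ be two solutions. Put $g\coloneqq\varphi-\psi$ and
$q(\Theta)\coloneqq-\int g\,dd^cg\wedge\Theta\geq0$. By the Cauchy--Schwarz
inequality for \eqref{eq:hodge}, $q(\Theta)=0$ implies $dd^cg\wedge\Theta=0$. We
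have
\[
\sum_{j=0}^{n-1}q(\theta_\varphi^j\wedge\theta_\psi^{n-1-j})
=-\int g\,\bigl(\MA_\theta(\varphi)-\MA_\theta(\psi)\bigr)=0,
\]
so each summand vanishes. If $q$ vanishes on $\theta_\varphi\wedge\Theta'$ and on
$\theta_\psi\wedge\Theta'$, then $(dd^cg)^2\wedge\Theta'=0$, and by symmetry
\[
q(\theta\wedge\Theta')=q(\theta_\varphi\wedge\Theta')
+\int\varphi\,(dd^cg)^2\wedge\Theta'=0 .
\]
By induction, $q$ vanishes on all products of $\theta$, $\theta_\varphi$ and
$\theta_\psi$. As $0\leq\omega-\theta\leq k\theta$, it also vanishes on all
products of $\omega_\varphi$ and $\omega_\psi$. Hence
$\MA_\omega(\varphi)=\MA_\omega(\psi)$, and $g$ is constant by the theorem of Yuan
and Zhang.
\end{proof}

\end{document}
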